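# Elementary equivalence versus isomorphism: the uniform and the geometric problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a single formula in the language of rings parametrizes the finite subsets of every infinite finitely generated field. The same holds for function fields of dimension at least two over algebraically closed or real closed fields. There are two main consequences. First, every arithmetical class of infinite finitely generated fields is cut out by one sentence. This answers a question of Poonen, and it makes the theorem of Dittmann and Pop uniform in the dimension and unconditional in characteristic two. Second, elementarily equivalent function fields over an algebraically closed field are isomorphic, in every dimension and characteristic. This solves the geometric form of Pop's problem.

## 1. Introduction

All formulas are in the language of rings. A *function field* $K/k$ is a finitely generated transcendental extension in which $k$ is relatively algebraically closed. Its *dimension* is its transcendence degree over $k$.

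### Previous results

Pop [P1] asked whether elementary equivalence implies isomorphism in two settings: for finitely generated fields, and for function fields over an algebraically closed field.

**Finitely generated fields.** Rumely [Ru] treated global fields, and Pop [P2] treated Kronecker dimension two. Scanlon [Sc] reduced the general case to the definability of valuations. Dittmann and Pop [DP] then proved that each finitely generated field is characterized among such fields by one sentence, and is bi-interpretable with $\mathbb Z$ if it is infinite. In characteristic two and dimension greater than three, they assume resolution of singularities.

Their formulas depend on the dimension. They therefore leave open Poonen's question [Po, Question 1.8]: is every "reasonable" class of finitely generated fields cut out by one sentence? They also ask about function fields over $\mathbb C$, $\mathbb R$ and $\mathbb Q_p$.

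**Algebraically closed base fields.** Curves were studied by Duret [Du], Pierce [Pi] and Vidaux [Vi]. In higher dimension, Pop [P1] proved that elementary equivalence implies isomorphism for function fields of general type. To my knowledge, the general case has remained open already for surfaces.

Among recent related results, Becher, Daans and Dittmann [BDD] define valuations on curves over many base fields that are not algebraically closed. Fehm [Fe], with a companion paper, gives an existential definition of $\overline{\mathbb F}_p[t]$ in $\overline{\mathbb F}_p(t)$.

### New results

Say that *finite sets are uniformly definable* in a class of fields if there is one formula $\varepsilon(x,\bar y)$ such that, in each field $K$ of the class, the sets
$$\{a\in K: K\models\varepsilon(a,\bar b)\},\qquad \bar b \text{ a tuple in } K,$$
are exactly the finite subsets of $K$.

**Theorem A.** *Finite sets are uniformly definable in each of the following classes:*

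1. *all infinite finitely generated fields;*
2. *all function fields of dimension at least two over algebraically closed or real closed fields;*
3. *for a fixed prime $p$, all function fields of dimension one over algebraically closed fields of characteristic $p$;*
4. *for a given function field $K$ over a finite extension $k$ of $\mathbb Q_p$, all function fields over $k$ that satisfy a certain sentence true in $K$.*

Let $K$ be finitely generated and let $a_1,\dots,a_r\in K$. A *presentation* of $(K,\bar a)$ consists of an integer $n\ge r$ and finitely many generators of a prime ideal $I\subset\mathbb Z[X_1,\dots,X_n]$, such that there is an isomorphism $\operatorname{Frac}(\mathbb Z[X]/I)\cong K$ sending $X_i$ to $a_i$ for $i\le r$. We code presentations effectively by natural numbers.

An isomorphism-closed class of such pairs is *arithmetical* if the set of its presentations is definable in $(\mathbb N,+,\cdot)$. For $r=0$ this is the notion of a reasonable class, suggested by Hrushovski and used in [Po].

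**Theorem B.** *Fix $r\ge 0$. An isomorphism-closed class of pairs $(K,\bar a)$, with $K$ infinite and finitely generated and $\bar a\in K^r$, is defined among finitely generated fields by a single formula if and only if it is arithmetical.*

*In particular, every finitely generated field is characterized among finitely generated fields by one sentence. The infinite ones are bi-interpretable with $\mathbb Z$, using parameters, by formulas independent of the field.*

The restriction to infinite fields is necessary, because the set of primes $p$ for which $\mathbb F_p$ satisfies a given sentence is computable. Examples of properties expressed by one sentence are having positive even transcendence degree, being formally real, and being purely transcendental over $\mathbb Q$.

**Theorem C.**

1. *Let $k$ be algebraically closed. Two function fields over $k$ are elementarily equivalent if and only if they are isomorphic as fields.*
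2. *Let $K$ be a function field over an algebraically closed field $k$, of dimension at least two or of positive characteristic. One sentence characterizes $K$ up to isomorphism among all function fields over algebraically closed fields of cardinality $|k|$.*
3. *Let $K/k$ be a function field. Suppose that it is as in (2), or that $k$ is real closed and the dimension is at least two, or that $k$ is a finite extension of $\mathbb Q_p$. One sentence with parameters in $k$ characterizes $K$ up to $k$-isomorphism among the function fields over $k$.*

**Corollary D.** *In each class of Theorem A, the finitely generated subrings and the prime divisors form uniformly definable families. In classes (2)–(4), so do the finitely generated $k$-subalgebras. In class (2), rationality, stable rationality and unirationality are each expressed by one sentence, independent of the dimension.*

For example, $\mathbb Z$ and $\mathbb C[x,y]$ are definable in $\mathbb C(x,y)$, the latter with parameters. We make no such claim for $\mathbb C(t)$, to which our coding does not apply.

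### The idea

Given $a_1,\dots,a_N\in K^\times$, choose large distinct primes $n_1,\dots,n_N$. The Chinese remainder theorem, applied to exponents, gives one element that is congruent to $a_i$ modulo $n_i$-th powers for every $i$. Do the same for the $a_i-1$ and the $a_i-t$, where $t$ is nonconstant. By the $abc$ inequality for function fields, these three power classes determine $a_i$.

Thus three elements code a sequence of any length, in a multiplicative analogue of Gödel's $\beta$-function. To decode it, we must define "$z$ is an $n$-th power" with $n$ as a variable. In dimension at least two, this requires only the relation of algebraic dependence between *two* elements. This is why the formulas do not depend on the dimension.

### Conventions and quoted results

"Uniformly" means "by formulas that are the same throughout the class". For a function field $K/k$, put
$$\Gamma=K^\times/k^\times .$$
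We write $\Gamma$ additively, with $[x]$ the class of $x$. It is a nonzero free abelian group, since it embeds in the divisor group of a normal projective model.

We use the following results.

**(F1)** [Po, Theorems 1.1, 1.3, 1.4]. Among all finitely generated fields, characteristic zero is expressed by one sentence. The relative algebraic closure $k$ of the prime field is uniformly definable, and so is algebraic dependence of two elements over $k$.

**(F2)** [Ru]. In global fields, a copy of $\mathbb N$ and a Gödel function encoding all finite sequences are uniformly definable. In positive characteristic, the copy of $\mathbb N$ consists of the powers of a nonconstant parameter. Taking ranges of coded sequences shows that finite sets are uniformly definable in global fields.

**(F3)** [P2, Theorem 1.2]; see [DP, Remark 4.4]. In function fields of dimension one over number fields, the valuation rings of the places of $K/k$ form a uniformly definable family.

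**(F4)** [PP, Theorems 1.4, 1.7 and Corollary 1.9]. The constant field $k$ is uniformly definable in function fields over large fields. These include algebraically closed, real closed and $p$-adic fields. Algebraic dependence of two elements over $k$ is uniformly definable when $k$ is algebraically closed or real closed. When $k$ is a finite extension of $\mathbb Q_p$, it is definable without parameters by a formula that may depend on $K$.

**(F5)** [BDD, Theorem I]. In a function field of dimension one over a finite extension $k$ of $\mathbb Q_p$, one formula with varying parameters defines the valuation rings of all places of $K/k$.

The family in (F5) can be made to consist of exactly these rings, since being a nontrivial valuation ring containing $k$ is a first-order condition on the parameters.

## 2. Coding by power classes

The height estimate in the next lemma is the Mason–Stothers argument [Ma].

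**Lemma 2.1.** *Let $K/k$ be a function field, let $t\in K\setminus k$, and let $a\in K\setminus\{0,1,t\}$. For all sufficiently large $n$, the only $x\in K$ satisfying*
$$\frac{x-c}{a-c}\in k^\times K^{\times n}\qquad\text{for } c=0,1,t$$
*is $x=a$.*

*Proof.* Extend $t$ to a transcendence basis $t,t_2,\dots,t_d$. Let $F$ be the algebraic closure of $k(t_2,\dots,t_d)$ in an algebraic closure of $K$. Replacing $K/k$ by $KF/F$, we may assume that $k$ is algebraically closed and that $K$ is the function field of a smooth projective curve, of genus $g$.

Let $h(y)$ be the degree of the polar divisor of $y$. It is subadditive on sums, products and quotients, and $h(y^n)=nh(y)$. Put $H=h(a)+h(t)$.

Let $x$ be a solution, and write $x-c=(a-c)u_c^n$ with $u_c\in K^\times$. Then
$$n\,h(u_c)\le h(x)+2H. \tag{1}$$
Let $S$ be the set of zeros and poles of $t$, $x$, $x-1$ and $x-t$. Each zero or pole of $x-c$ is a zero or pole of $a-c$ or of $u_c$. Hence
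$$|S|\le 8H+\frac{6\,(h(x)+2H)}{n}. \tag{2}$$

Put $q=1$ in characteristic zero. In characteristic $p$, let $q$ be the largest power of $p$ with $t\in K^q$. Since $t$ is the quotient of $x$ by $x/t$, at least one $y\in\{x,x/t\}$ is nonconstant and has inseparable degree $q'\le q$. Write $y=y_0^{q'}$ with $y_0$ separable.

For either choice of $y$, the points where $y_0$ takes the value $0$, $1$ or $\infty$ lie in $S$. The Riemann–Hurwitz formula gives
$$2g-2\ge -2h(y_0)+\bigl(3h(y_0)-|S|\bigr).$$
Therefore
$$h(x)\le h(y)+h(t)\le q(2g+|S|)+H.$$
If $n\ge12q$, this inequality and (2) give
$$h(x)\le B:=4H+2q(2g+8H).$$
The bound $B$ depends on neither $x$ nor $n$.

If also $n>B+2H$, then (1) shows that each $u_c$ is constant. Thus $x-c=\lambda_c(a-c)$ with $\lambda_c\in k^\times$. If $a\notin k$, the equation $\lambda_0a-1=\lambda_1(a-1)$ gives $\lambda_0=\lambda_1=1$. If $a\in k$, then $x\in k$, and $x-t=\lambda_t(a-t)$ gives $\lambda_t=1$. In both cases $x=a$. ∎

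**Proposition 2.2.** *Consider a class of function fields in which $(\mathbb N,+,\cdot)$ is uniformly interpreted. Let $n_0<n_1<\cdots$ be pairwise coprime positive integers, and put $G_j=k^\times K^{\times n_j}$. If the relation $z\in G_j$ between $z\in K$ and $j\in\mathbb N$ is uniformly definable, then finite sets are uniformly definable.*

*Proof.* Take parameters $t,s,b_1,b_2,b_3\in K$ and $i,N\in\mathbb N$, and put $(c_1,c_2,c_3)=(0,1,t)$. Consider the system
$$x+s-c_\nu\in b_\nu G_j\qquad(\nu=1,2,3). \tag{$3_j$}$$
Let $X$ be the set of $x\in K$ such that, for some $j$ with $i\le j<i+N$, the element $x$ is the *unique* solution of $(3_j)$. This set is uniformly definable from the parameters, and it has at most $N$ elements. To tuples that do not represent parameters of this form we assign the empty set.

It remains to obtain every finite set $\{a_0,\dots,a_{N-1}\}$. Choose $t\notin k$, and choose $s$ such that no $a_r+s$ lies in $\{0,1,t\}$. Choose $i$ so large that Lemma 2.1 applies to every $a_r+s$ and every $n\ge n_i$.

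By the Chinese remainder theorem, there are integers $e_0,\dots,e_{N-1}$ with
$$e_r\equiv1\pmod{n_{i+r}},\qquad e_r\equiv0\pmod{n_{i+r'}}\quad(r'\ne r,\ 0\le r'<N).$$
Put
$$b_\nu=\prod_{r=0}^{N-1}(a_r+s-c_\nu)^{e_r}.$$
Then $b_\nu G_{i+r}=(a_r+s-c_\nu)G_{i+r}$. By Lemma 2.1, the unique solution of $(3_{i+r})$ is $a_r$. Hence $X=\{a_0,\dots,a_{N-1}\}$. ∎

Say that *powers are uniformly definable* in a class of function fields if $k$ is uniformly definable, the ring $\mathbb Z$ is uniformly interpreted, and the natural action $\mathbb Z\times\Gamma\to\Gamma$ is uniformly definable.

**Corollary 2.3.** *If powers are uniformly definable, then so are finite sets.*

*Proof.* The set $\mathbb N$ and the increasing enumeration $j\mapsto n_j$ of the primes are definable in the ring $\mathbb Z$. We have $z\in G_j$ if and only if $z\ne 0$ and $[z]\in n_j\Gamma$. Apply Proposition 2.2. ∎

## 3. From finite sets to polynomials

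The next lemma is a standard argument from weak second-order logic. We code polynomials in $\mathbb Z[X_1,X_2,\dots]$ effectively by natural numbers.

**Lemma 3.1.** *Consider a class of fields $K$, each with a uniformly definable infinite subfield $F$, possibly $K$ itself. Suppose that the finite subsets of $F$ form a uniformly definable family. Then $(\mathbb N,+,\cdot)$ and the set $F^{<\omega}$ of finite sequences are uniformly interpreted. Moreover, the following maps are uniformly definable: length, $(\bar a,i)\mapsto a_i$, and evaluation $(P,\bar a)\mapsto P(\bar a)$ of integer polynomials.*

*Proof.* Fix $r$. For finite $A,B\subset F$ and $\lambda\in F^r$, the set
$$\{x\in A^r:\lambda_1x_1+\dots+\lambda_rx_r\in B\}$$
is finite. Every finite subset of $F^r$ has this form: since $F$ is infinite, some linear form is injective on $A^r$. We can therefore quantify over finite relations of any fixed arity.

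Interpret $\mathbb N$ as the finite subsets of $F$ modulo the existence of a bijection. Addition and multiplication are defined by bijections with disjoint unions and Cartesian products.

Represent a sequence by a finite set $I\subset F$, a linear order on $I$, and a function $I\to F$. Its length is $|I|$, and its $i$-th entry is the value at the element with $i-1$ predecessors. Identify representatives with the same length and entries.

From the code of $P$ one can compute a finite list of instructions for evaluating it. Each instruction takes $0$, $1$ or an input, or else adds, subtracts or multiplies two earlier values. Computable functions are definable in $\mathbb N$. So $P(\bar a)=b$ is expressed by saying that some finite sequence obeys these instructions and ends in $b$. ∎

Suppose now that $F=K$, and that $k$ is a uniformly definable infinite subfield. We can then also quantify over polynomials with coefficients in $k$, by writing them as $P(\bar d,X)$ with $P$ an integer polynomial and $\bar d\in k^{<\omega}$. Their evaluation is definable. Identities between them are definable too, since these can be tested at all tuples from $k$.

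## 4. Defining powers

### 4.1. Dimension at least two

The following lemma is a case of the group configuration for $\mathbb G_m$. Statements of this kind were used by Evans and Hrushovski [EH] and by Bogomolov and Tschinkel [BT]. We give a direct proof.

**Lemma 4.1.** *Let $x,y\in K$ be algebraically independent over $k$, and let $x',y'\in K^\times$. The following are equivalent.*

1. *The elements $x'$, $y'$ and $x'y'$ are algebraic over $k(x)$, $k(y)$ and $k(xy)$, respectively.*
2. *There is $r\in\mathbb Q$ with $[x']=r[x]$ and $[y']=r[y]$ in $\Gamma\otimes\mathbb Q$.*

*Proof.* Clearly (2) implies (1). Assume (1). In an algebraic closure $\Omega$ of $K$, let $\bar k$, $A$, $B$ and $C$ be the algebraic closures of $k$, $k(x)$, $k(y)$ and $k(xy)$. The fields $A$ and $B$ are algebraically independent over the algebraically closed field $\bar k$, so they are linearly disjoint over it. Also $A\cap C=\bar k$.

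Every $\sigma\in\operatorname{Aut}(A/\bar k(x))$ therefore extends to an automorphism of $\Omega$ that fixes $B$ pointwise. This extension fixes $xy$, so it preserves $C$. Hence
$$\frac{\sigma(x')}{x'}=\frac{\sigma(x'y')}{x'y'}\in A\cap C=\bar k.$$
Thus all roots of the minimal polynomial of $x'$ over $\bar k(x)$ are constant multiples of $x'$. Its constant term shows that a positive power of $x'$ lies in $\bar k(x)$. The same argument applies to $y'$.

Choose $N\ge1$ with $x'^N=f(x)$ and $y'^N=g(y)$, where $f,g\in\bar k(T)$. The field $\bar k(xy)$ is relatively algebraically closed in $\bar k(x,y)=\bar k(xy)(x)$. Hence
$$f(x)g(y)=w(xy)$$
for some $w\in\bar k(T)$.

The polynomials $x$, $y$, $x-c$, $y-c$ and $xy-c$, for $c\in\bar k^\times$, are pairwise nonassociate irreducibles of $\bar k[x,y]$. Unique factorization forces $f(x)=\alpha x^m$ and $g(y)=\beta y^m$, with the same $m\in\mathbb Z$. Finally $\alpha,\beta\in K\cap\bar k=k$. So (2) holds with $r=m/N$. ∎

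**Proposition 4.2.** *Consider a class of function fields of dimension at least two. If $k$ and algebraic dependence of two elements over $k$ are uniformly definable, then powers are uniformly definable.*

*Proof.* Let $T(x,x';y,y')$ say that $x,y$ are algebraically independent, that $x'y'\neq0$, and that condition (1) of Lemma 4.1 holds. This is uniformly definable.

Let $D$ be the set of pairs $(x,x')\in(K\setminus k)\times K^\times$ such that $[x']=r[x]$ for some $r\in\mathbb Q$. This $r$ is unique; call it $\rho(x,x')$.

We claim that two pairs $(x,x')$ and $(y,y')$ lie in $D$ and have the same value of $\rho$ if and only if
$$\exists z,z'\ \bigl(T(x,x';z,z')\wedge T(y,y';z,z')\bigr).$$
Sufficiency follows from Lemma 4.1. For necessity, let $m/N$ be the common value, with $N\ge 1$. The relative algebraic closures of $k(x)$ and $k(y)$ are proper subfields of $K$, so some $u\in K$ lies in neither. Take $z=u^N$ and $z'=u^m$.

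Thus $D$ and the equivalence relation given by $\rho$ are uniformly definable. Since $\Gamma$ is free and nonzero, a rational number $r$ is an integer exactly when $r\Gamma\subset\Gamma$. So $\rho(x,x')\in\mathbb Z$ exactly when every $y\in K\setminus k$ is the first entry of a pair equivalent to $(x,x')$.

This interprets the set $\mathbb Z$ together with its action on $\Gamma$. The action is faithful, so it defines the ring operations through the identities $(m+n)\gamma=m\gamma+n\gamma$ and $(mn)\gamma=m(n\gamma)$. ∎

### 4.2. Curves with definable places

**Proposition 4.3.** *Consider a class of function fields of dimension one over infinite fields. If $k$ and the family of valuation rings of places of $K/k$ are uniformly definable, then powers are uniformly definable.*

*Proof.* Write $\mathfrak m_P$ for the maximal ideal at a place $P$. For $t\in K\setminus k$ and $f\in K^\times$, the set
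$$\{c\in k: t-c\in\mathfrak m_P\text{ and } f\in\mathfrak m_P\text{ for some }P\}$$
is finite. Taking $f=\prod_{c\in A}(t-c)$ gives any prescribed finite set $A\subset k$. By Lemma 3.1 with $F=k$, we uniformly interpret $\mathbb N$ and define the map $(c,n)\mapsto c^n$ on $k\times\mathbb N$.

For $u,v\in K^\times$, we have $v=u^n$ if and only if
$$\forall c\in k\ \ \forall P\quad \bigl(u-c\in\mathfrak m_P\ \Rightarrow\ v-c^n\in\mathfrak m_P\bigr).$$
Indeed, since $k$ is infinite, this condition makes $v-u^n$ vanish at infinitely many places. The converse is clear. Passing from $\mathbb N$ to $\mathbb Z$ completes the proof. ∎

### 4.3. Curves in positive characteristic

Fix $p>0$. In this subsection, $K$ has dimension one over an algebraically closed field $k$ of characteristic $p$. The field $k$ is uniformly definable by (F4).

We adapt the definition of Frobenius orbits due to Pheidas [Ph] and to Eisenträger and Shlapentokh [ES]. Quantifying over all constants makes it independent of the genus. Put $\wp(K)=\{z^p-z:z\in K\}$. For $x,y\in K\setminus k$, let $A(x,y)$ be the condition
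$$\forall c\in k\ \ \exists c'\in k\qquad \frac1{x-c}-\frac1{y-c'}\in\wp(K).$$

**Lemma 4.4.** *The condition $A(x,y)$ holds if and only if $y\in x^{p^j}+k$ for some $j\in\mathbb Z$. Moreover,*
$$\mathrm{Fr}(x,y):=A(x,y)\wedge A(1/x,1/y)$$
*holds if and only if $y=x^{p^j}$ for some $j\in\mathbb Z$.*

*Proof.* We have $z^p\equiv z$ modulo $\wp(K)$, and $k$ is perfect. So the truth of $A(x,y)$ is unchanged when $x$ or $y$ is replaced by its $p$-th power. Since $A(x,x+e)$ holds for $e\in k$, this proves sufficiency in the first assertion. For necessity, it allows us to assume that neither $x$ nor $y$ is a $p$-th power in $K$.

Both are then separable maps to $\mathbb P^1$. For all but finitely many $c\in k$, every zero $P$ of $x-c$ is simple, and $y(P)$ is finite and is not a branch value of $y$. Fix such $c$ and $P$, and choose $c'$ with
$$f=\frac1{x-c}-\frac1{y-c'}\in\wp(K).$$
An element of $\wp(K)$ has no simple pole. Therefore $y(P)=c'$, and so all zeros of $y-c'$ are simple. Now $f$ has at most simple poles. It thus has no poles and is constant.

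Cancellation of the poles at $P$ gives $(dy/dx)(P)=1$. This holds at infinitely many points, so $dy=dx$. The equation $df=0$ then gives $(y-c')^2=(x-c)^2$. Together with $dy=dx$, this yields $y-c'=x-c$, proving the first assertion.

If $\mathrm{Fr}(x,y)$ holds, then $y=x^q+e$ and $1/y=x^{-q'}+e'$, with $q,q'\in p^{\mathbb Z}$ and $e,e'\in k$. Comparing degrees gives $q=q'$. Multiplying the two equations gives $e'x^q+ex^{-q}+ee'=0$, so $e=e'=0$. The converse is clear. ∎

**Proposition 4.5.** *Finite sets are uniformly definable in class (3) of Theorem A.*

*Proof.* Suppose that $y=x^{p^j}$ with $x\notin k$. For $c,c'\in k$, comparing degrees shows that $\mathrm{Fr}(x-c,y-c')$ holds exactly when $c'=c^{p^j}$. So the pair $(x,y)$ defines the automorphism $\phi^j:c\mapsto c^{p^j}$ of $k$, and this automorphism determines $j$.

The pairs satisfying $\mathrm{Fr}$, modulo equality of these automorphisms, therefore interpret the set $\mathbb Z$. The relation $v=u^{p^j}$ on $K\times K\times\mathbb Z$ is uniformly definable.

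Addition on $\mathbb Z$ is composition of automorphisms. We have $j\ge0$ exactly when $u^{p^j}\in K$ for every $u\in K$. We have $i\mid j$ exactly when the fixed field of $\phi^i$ is contained in that of $\phi^j$. By J. Robinson [Ro], addition and divisibility define multiplication on $\mathbb N$.

Let $\ell_j$ be the $j$-th prime, and put
$$n_j=\frac{p^{\ell_j}-1}{p-1}.$$
These integers are pairwise coprime, because $\gcd(p^{\ell_i}-1,p^{\ell_j}-1)=p-1$ for $i\ne j$. Since $\Gamma$ is torsion-free,
$$z\in k^\times K^{\times n_j}\iff \exists u\in K^\times\quad z^{p-1}\in k^\times\cdot u^{p^{\ell_j}}/u.$$
Proposition 2.2 now applies. ∎

## 5. Proof of Theorem A

**Class (1).** By (F1), sentences divide the infinite finitely generated fields into three subclasses:

- global fields;
- function fields of dimension one over number fields;
- function fields of dimension at least two over finite fields or number fields.

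Finite sets are uniformly definable in the first subclass by (F2). Powers are uniformly definable in the second by (F1), (F3) and Proposition 4.3, and in the third by (F1) and Proposition 4.2. Apply Corollary 2.3, and combine the three formulas by a case distinction.

**Class (2).** Apply (F4), Proposition 4.2 and Corollary 2.3.

**Class (3).** This is Proposition 4.5.

**Class (4).** By (F4), (F5) and Propositions 4.2 and 4.3, powers are definable in $K$ without parameters. Fix formulas that do this, using the uniform formula of (F4) for $k$. Let $\sigma$ be the sentence saying that these formulas define:

- a commutative unital ring $Z$ with $|Z/2Z|=2$;
- a $Z$-module structure on the group $\Gamma$, in which some element has zero annihilator.

Then $K\models\sigma$. Let $L/k$ be any function field satisfying $\sigma$. The additive group of its ring $Z$ embeds in the free abelian group $L^\times/k^\times$, so it is free. It has rank one, because $|Z/2Z|=2$. A unital ring with infinite cyclic additive group is $\mathbb Z$, and an abelian group has only one $\mathbb Z$-module structure.

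The same formulas therefore define powers in every such $L$. Apply Corollary 2.3. ∎

## 6. Proofs of Theorem B and Corollary D

**Proof of Theorem B.** A finitely generated field is interpreted in $\mathbb N$ uniformly in its presentation. So every class defined by a formula is arithmetical.

For the converse, first note that being infinite is expressed by one sentence among finitely generated fields. By (F1), we can say that the characteristic is zero or that $K\ne k$. We may therefore work in infinite fields, where Theorem A and Lemma 3.1 apply with $F=K$.

Let $e$ code a presentation, with $n_e$ variables and ideal $I_e$. The relation $P\in I_e$ is computably enumerable, and hence definable in $\mathbb N$. So there is one formula $\mathrm{Pres}(e,\bar g)$, with $e\in\mathbb N$ and $\bar g\in K^{<\omega}$, which says:

- the sequence $\bar g$ has length $n_e$;
- for every $P\in\mathbb Z[X_1,\dots,X_{n_e}]$, we have $P(\bar g)=0$ if and only if $P\in I_e$;
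- every element of $K$ equals $P(\bar g)/Q(\bar g)$ for some such $P,Q$ with $Q(\bar g)\ne0$.

This formula holds exactly when $X_i\mapsto g_i$ induces an isomorphism $\operatorname{Frac}(\mathbb Z[X]/I_e)\cong K$.

If $E\subset\mathbb N$ is the set of presentations of an arithmetical class, then that class is defined by
$$\exists e\in E\ \ \exists\bar g\quad\bigl(\mathrm{Pres}(e,\bar g)\wedge g_1=a_1\wedge\dots\wedge g_r=a_r\bigr).$$
For a fixed presentation $e$ of an infinite field $K$, the sentence $\exists\bar g\,\mathrm{Pres}(e,\bar g)$ characterizes $K$ among infinite finitely generated fields. A finite field is characterized by its cardinality.

Finally, take as parameter a tuple in $K$ that codes a generating sequence $\bar g$. The length of this tuple does not depend on $K$. The uniformly definable map $(P,Q)\mapsto P(\bar g)/Q(\bar g)$ identifies $K$ with its copy inside the interpreted $\mathbb N$. In the other direction, a copy of $(\mathbb N,+,\cdot)$ interpreted in $\mathbb N$ is definably isomorphic to $\mathbb N$, by recursion along its successor function. This gives a uniform bi-interpretation with $\mathbb N$, and hence with $\mathbb Z$. ∎

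The sentence characterizing an infinite $K$ is obtained by inserting a numeral into one fixed formula. It is therefore computable from a presentation of $K$, and its number of quantifier alternations is bounded independently of $K$.

**Proof of Corollary D.** By Section 3, the rings $\mathbb Z[\bar a]$, and in classes (2)–(4) the rings $k[\bar a]$, are uniformly definable from $\bar a\in K^{<\omega}$. Their ideals are finitely generated. So their ideals, and their localizations at prime ideals, also form uniformly definable families.

The prime divisors of a finitely generated field are exactly the localizations of rings $\mathbb Z[\bar a]$ that are nontrivial valuation rings of $K$. The prime divisors of $K/k$ have the same description with $k[\bar a]$. Being a nontrivial valuation ring of $K$ is a first-order condition.

Rationality says that some algebraically independent finite sequence generates $K$ over $k$. For the other two properties, quantify over a generating sequence of $K/k$. Its ideal of relations defines an affine model $V$. One then asserts, for some $m$ and $n$, the existence of a dominant rational map $\mathbb A^n\dashrightarrow V$, or of mutually inverse rational maps between $V\times\mathbb A^m$ and $\mathbb A^n$. Such maps are finite lists of quotients of polynomials over $k$. The required conditions involve only quantification over polynomials, polynomial identities, and membership in the ideal of $V$. They are expressible by Section 3. ∎

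## 7. Proof of Theorem C

**Part (3).** The field $K$ lies in one of the classes (2)–(4) of Theorem A. Among function fields over $k$, membership in that class is expressed by a sentence, by (F4) or by the definition of class (4). We include this sentence, and may then use Section 3 in every field under consideration.

Choose generators $g_1,\dots,g_n$ of $K/k$. Write their ideal of relations in $k[X_1,\dots,X_n]$ as
$$\bigl(f_1(\bar c,X),\dots,f_m(\bar c,X)\bigr),$$
where $f_i\in\mathbb Z[Y,X]$ and $\bar c$ is a finite tuple in $k$.

Let $\theta(\bar y)$ say that $\bar y$ is a tuple of constants and that there exist $x_1,\dots,x_n$ with the following properties:

- every element of the field is a quotient of two polynomials in $\bar x$ with constant coefficients;
- a polynomial with constant coefficients vanishes at $\bar x$ if and only if it lies in the ideal generated by the $f_i(\bar y,X)$.

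This is a first-order formula by Section 3. Let $L/l$ be a function field in the class, and let $\bar c'$ be a tuple in $l$. Then $L\models\theta(\bar c')$ if and only if the $f_i(\bar c',X)$ generate a prime ideal of $l[X]$ and
$$L\cong\operatorname{Frac}\bigl(l[X]/(f_1(\bar c',X),\dots,f_m(\bar c',X))\bigr)\quad\text{over } l. \tag{4}$$
Taking $l=k$ and $\bar c'=\bar c$ proves (3).

**Part (2).** By (F4), one sentence again expresses membership in the class of Theorem A containing $K$, now among function fields over all algebraically closed fields. Let $\theta_K$ be the conjunction of that sentence and the following two assertions.

- The absolute transcendence degree of the constant field equals that of $k$ if the latter is finite, and is infinite otherwise.
- Some tuple $\bar y$ satisfies $\theta(\bar y)$ and has the same ideal of relations in $\mathbb Z[Y]$ as $\bar c$.

The first assertion is first-order because algebraic independence of a finite sequence over the prime field is definable by Lemma 3.1. The second is first-order because the ideal is finitely generated, so membership in it is arithmetical. This ideal also determines the characteristic.

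Clearly $K\models\theta_K$. Suppose that $L/l$ satisfies $\theta_K$, with witness $\bar c'$, where $l$ is algebraically closed and $|l|=|k|$. Then $k$ and $l$ have the same characteristic and the same absolute transcendence degree. By Steinitz's theorem, $\bar c\mapsto\bar c'$ extends to an isomorphism $k\to l$. By (4), it extends further to an isomorphism $K\to L$.

**Part (1).** By (2), only the case of two curves in characteristic zero remains. This case is essentially contained in [Du, Pi, Vi]. We include an argument for completeness.

Let $K=k(C)$ and $L=k(D)$ be elementarily equivalent, with $C$ and $D$ smooth and projective. The curves of a given genus all occur in one algebraic family $(X_s)$ defined over $\mathbb Q$. The curve $C$ dominates $X_s$ exactly when $X_s$ has a nonconstant $K$-point. By (F4), this is a first-order condition on the constant tuple $s$.

The genus of $C$ is the largest genus of a curve that it dominates. Hence $C$ and $D$ have the same genus $g$. If $g=0$, we are done.

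Suppose that $g\ge2$. A dominant map between curves of genus $g$ is then an isomorphism. So for each closed $\mathbb Q$-subvariety of the moduli space $M_g$, a sentence says that the moduli point of the curve lies on it. The moduli points of $C$ and $D$ thus have the same locus over $\mathbb Q$. They are conjugate under $\operatorname{Aut}(k)$, and so $K\cong L$.

Suppose that $g=1$. If $j(C)$ is algebraic over $\mathbb Q$, then $D$ dominates a curve whose invariant is a conjugate of $j(C)$. The two are isogenous, so $j(D)$ is algebraic. By symmetry, the invariants $j(C)$ and $j(D)$ are both algebraic or both transcendental. In the latter case they are conjugate under $\operatorname{Aut}(k)$, and we are done.

So let $j=j(C)$ be algebraic. It has finitely many conjugates, so $(K,j)\equiv(L,j')$ for one of its conjugates $j'$. After replacing $D$ by a conjugate, we may assume that $j'=j$.

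Fix a prime $\ell$. In $K$, the curve $C$ has a nonconstant point that does not lift along any isogeny $C'\to C$ of degree $\ell$, namely its generic point. This is a first-order property of $j$, so it holds in $L$. An isogeny onto $C$ of degree divisible by $\ell$ factors through some such $C'\to C$. Hence, for every $\ell$, there is an isogeny $D\to C$ of degree prime to $\ell$.

If $C$ has no complex multiplication, then $\operatorname{Hom}(D,C)$ is cyclic, and its generator must have degree one. Otherwise, the orders $\operatorname{End}(C)$ and $\operatorname{End}(D)$ agree after localization at every prime, so they are equal. By the theory of complex multiplication, $j(C)$ and $j(D)$ are then conjugate over $\mathbb Q$. In both cases $K\cong L$. ∎

The proof of (2) also shows that the theory of such a function field detects whether its constant field has finite absolute transcendence degree. For instance, $\overline{\mathbb Q}(x,y)$ and $\mathbb C(x,y)$ are not elementarily equivalent.
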